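\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\RR}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\eps}{\varepsilon}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\DD}{\mathsf D}
\newcommand{\tV}{\widetilde V}

\title[Blow-up for the 3D critical ZK equation]
{Finite time blow-up for the mass critical\\ Zakharov--Kuznetsov equation in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
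We prove that the three dimensional mass critical Zakharov--Kuznetsov equation has
solutions in the energy space that blow up in finite time. For every $\nu>1$, there is
such a solution with initial data arbitrarily close to the ground state and with
$\|\nabla u(t)\|_{L^2}$ of the order of $(T-t)^{-\nu}$. To our knowledge, blow-up for this
equation had only been observed numerically.

The concentration of the soliton is forced by a slowly decaying tail, as in the
constructions of exotic blow-up for the critical generalized KdV equation. We take the tail
positive and larger than the radiation emitted by the soliton. The approximate solution
then avoids the point where the nonlinearity is singular, and it can be computed to any
order. As a result, the proof needs no virial coercivity property and no numerical input.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Presentation of the problem}
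This article is about the mass critical Zakharov--Kuznetsov equation in dimension three,
\begin{equation}\label{ZK}
\partial_t u+\partial_1\big(\Delta u+f(u)\big)=0,\qquad f(u)=|u|^{\frac43}u,\qquad
x=(x_1,x')\in\RR\times\RR^2,
\end{equation}
where $u$ is real and $\partial_1=\partial_{x_1}$. The quadratic version of the model
describes ion-acoustic waves in a magnetized plasma \cite{ZK}. The power $\frac73$ plays
in $\RR^3$ the role of the quintic power for the generalized Korteweg--de Vries equation
(gKdV).

The Cauchy problem for \eqref{ZK} was solved by Linares and Ramos \cite{LR}. Any
$u_0\in H^1(\RR^3)$ generates a unique maximal solution $u\in C([0,T),H^1)$, and
$\|\nabla u(t)\|_{L^2}\to\infty$ as $t\uparrow T$ if $T$ is finite. The precise statement
that we use is proved in Appendix~\ref{A}. The flow preserves $\|u\|_{L^2}$ and the energy
\[
E(u)=\frac12\int|\nabla u|^2-\int\Phi(u),\qquad \Phi(u)=\frac3{10}|u|^{\frac{10}3}.
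\]
It commutes with translations, with the reflection $(t,x_1)\mapsto(-t,-x_1)$, and with the
scaling $u\mapsto\lambda^{3/2}u(\lambda^3t,\lambda x)$, which is an isometry of $L^2$.

Let $Q\in H^1$ be the positive radial solution of $-\Delta Q+Q=Q^{7/3}$, which is unique
by \cite{Kw}. Then $Q(x_1-t,x')$ is a solitary wave of \eqref{ZK}, $E(Q)=0$, and
Weinstein's inequality \cite{W83} gives
\[
E(u)\ge\frac12\|\nabla u\|_{L^2}^2\Big(1-\big(\|u\|_{L^2}/\|Q\|_{L^2}\big)^{\frac43}\Big).
\]
Solutions with $\|u_0\|_{L^2}<\|Q\|_{L^2}$ are therefore global and bounded in $H^1$. The
basic question is whether solutions of larger mass can blow up. The computations of Klein,
Roudenko and Stoilov \cite{KRS} indicate that they can, and finite time blow-up is part of
the conjecture stated there. We know of no proof, even of blow-up in infinite time.

The question has been answered in lower dimensions. For the critical gKdV equation,
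blow-up is due to Merle \cite{Me01} and Martel and Merle \cite{MM}, and the stable regime
was described by Martel, Merle and Rapha\"el \cite{MMR1}. For the cubic
Zakharov--Kuznetsov equation in $\RR^2$, blow-up in finite or infinite time was proved in
\cite{FHRY}, and finite time blow-up in \cite{BGMY,CLY1}.

Two obstacles appear in dimension three. First, these proofs use the coercivity of a
virial quadratic form. In dimension two its verification is already computer assisted, and
we are not aware of an analogue for \eqref{ZK}. Second, the nonlinearity is only of class
$C^{2,1/3}$. This seems to exclude the usual substitute for such a property, namely an
approximate solution of very high order. One also cannot expect to start from a minimal
mass blow-up solution, since none exists in $H^1$ in dimension two \cite{CLY2}.

\subsection{Main result}
We prove that blow-up occurs for \eqref{ZK}, with a continuum of exponents.

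\begin{theorem}\label{T}
Let $\nu>1$ and $0<\delta<1$. There exists $u_0\in H^1(\RR^3)$ with
$\|u_0-Q\|_{H^1}\le\delta$ such that the corresponding solution $u$ of \eqref{ZK} blows up
at a finite time $T>0$. It has the form
\begin{equation}\label{form}
u(t,x)=\frac1{\lambda^{\frac32}(t)}Q\Big(\frac{x_1-\sigma(t)}{\lambda(t)},
\frac{x'}{\lambda(t)}\Big)+\tilde u(t,x),\qquad
\sup_{[0,T)}\|\tilde u(t)\|_{H^1}\le\delta,
\end{equation}
where $\lambda$ and $\sigma$ are $C^1$ functions, $\sigma(t)\to+\infty$ as $t\uparrow T$,
and for some $\ell>0$,
\begin{equation}\label{rate}
1-\delta\le\frac{\lambda(t)}{\ell\,(T-t)^\nu}\le1+\delta\qquad\text{for $t$ close to $T$}.
\end{equation}
Moreover, there is a universal constant $\nu_*>1$ such that for $\nu<\nu_*$ one can achieve
\[
\lambda(t)\sim\ell\,(T-t)^\nu,\qquad
\|\nabla u(t)\|_{L^2}\sim\frac{\|\nabla Q\|_{L^2}}{\ell\,(T-t)^\nu}\qquad\text{as }t\uparrow T.
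\]
\end{theorem}

In particular, $\|Q\|_{L^2}$ is the exact threshold for global existence in $H^1$, and the
solitary wave is unstable by finite time blow-up.

The initial data in Theorem~\ref{T} are built from a slowly decaying tail, and we only
prove that they belong to $H^1$. The theorem does not cover the smooth localized data
considered in \cite{KRS}, and it makes no claim of stability. For $\nu\ge\nu_*$, the ratio
in \eqref{rate} is asymptotic to a periodic function of $\log(T-t)$.

We take from the gKdV works of Martel, Merle and Rapha\"el \cite{MMR3} and Manatova
\cite{Ma} the idea of dictating the rate by a tail. There it produces new rates for an
equation that is known to blow up. Here it produces the blow-up itself, thanks to two
further ingredients.
\begin{enumerate}
\item The tail is positive and dominates the radiation, so that $f$ is smooth along the
approximate solution. For large $\nu$, this is obtained by making the tail oscillate.
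\item The remainder is controlled by one localized energy with no virial part. Its weight
depends on time and is designed to absorb the non-localized part of the profile. In the
same spirit, a weight adapted to the rate is built into the functional of \cite{Ma}.
\end{enumerate}

\subsection{Some related results}
For the critical gKdV equation, tails give all the exponents $\nu>\frac{11}{13}$
\cite{MMR3} and $\frac12<\nu<1$ \cite{Ma}. Martel and Pilod \cite{MP} obtained
$\frac37<\nu<\frac12$ by prescribing the residue at the blow-up time and solving the
equation away from the singularity. We follow this direction of time. The compactness
argument goes back to Merle \cite{Me90}.

The closest work on the Zakharov--Kuznetsov equation is that of Bozgan \cite{Bo}. He uses
tails to obtain all the exponents $\nu>\frac12$ in dimension two, relying on the virial
estimate of \cite{BGMY}. Our reduced system \eqref{formal} is the three dimensional
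counterpart of his. A transverse plateau in the tail, and the comparison of the tail with
its Taylor polynomial in time, also appear in \cite{Bo}. The profile $P$ and the constant
$c$ below are the analogues of those of \cite{BGMY,CLY1}. Monotonicity formulas for
localized energies of this equation are found in \cite{CMPS}. Compensating a polynomial
loss by an approximation of high order is a classical device in blow-up constructions;
see \cite{BW,KST}.

\subsection{Notation}
We write $(u,v)=\int uv$, $\langle y\rangle=(1+|y|^2)^{1/2}$ and $y_1^\pm=\max(\pm y_1,0)$.
Except in Lemma~\ref{L:L} and Appendix~\ref{A}, functions on $\RR^3$ are radial in the
last two variables, a property that \eqref{ZK} preserves. We set
\[
\Lambda=\frac32+y\cdot\nabla,\qquad L=-\Delta+1-f'(Q),\qquad \omega=t^{3\nu-1}.
\]
The parameters of the proof are chosen in the following order: a function $\lambda_*$
(which contains $\nu$), a small $\alpha^*$, a large $x_0$, large integers $M$ and $k$, and
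finally a small time $t_0$. Constants in $\lesssim$, $\approx$ and $O$ depend only on
$\lambda_*$. Constants in $\lesssim_k$ and $O_k$ may also depend on $x_0$, on $k$ and on
the orders of the derivatives and weights involved. We decrease $t_0$ whenever needed.

\subsection{Strategy of the proof}
By the reflection symmetry, it is enough to construct a solution on $(0,t_0]$ that blows
up as $t\downarrow0$. The soliton then comes from $x_1=-\infty$ and expands. We use the
variables
\[
y=\frac{(x_1-\sigma,x')}\lambda,\qquad \partial_s=\lambda^3\partial_t .
\]

\emph{Step 1. Role of the tail.} Let the soliton travel through a tail whose value on the
axis $x'=0$ is $h(x_1)$. Set $b=\lambda_s/\lambda$ and $r=\lambda^{3/2}h(\sigma)$. At main
order, the parameters obey
\begin{equation}\label{formal}
\lambda_s=b\lambda,\qquad \sigma_s=\lambda,\qquad b_s=cb^2+\kappa(r_s-2br),
\end{equation}
for universal constants $0<c<2$ and $\kappa>0$. With $e=(\kappa r-b)/\lambda^2$, this
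becomes
\begin{equation}\label{formal2}
\sigma_t=\frac1{\lambda^2},\qquad \kappa r=\lambda^2(\lambda_t+e),\qquad
e_t=(2-c)\frac{\lambda_t^2}\lambda .
\end{equation}
The quantity $-e$ is proportional to the energy of the soliton, and the last equation
describes its loss by radiation. Given $\lambda\approx t^\nu$, we read \eqref{formal2} as
a definition of $\sigma$, $e$ and $h$. The condition $\nu>1$ makes $\lambda_t^2/\lambda$
integrable at $0$ and puts the tail in $H^1$.

\emph{Step 2. The profile.} In the variable $y$, the soliton sits on a background of
height $r$ and leaves behind it a shelf of height $O(|b|)$. If $e\gg|\lambda_t|$, then
$r\gg|b|$ and the approximate solution is positive. We can then correct it any number of
times, until the error is $O(t^M)$.

\emph{Step 3. Energy estimates.} A localized energy $\cH$ of the remainder satisfies
$t\,\cH_t\le C_*(\cH+t^{2M+2})$. The constant $C_*$ is not small, but it does not depend
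on $M$. Taking $M$ large therefore closes the estimate.

\emph{Step 4. Construction.} We start from the approximate solution at a time $\tau>0$,
obtain bounds on $[\tau,t_0]$ that are uniform in $\tau$, and let $\tau\to0$.

\section{Definition of the tail}\label{S:tail}
The constants $c\in(0,2)$ and $\kappa>0$, and the bounded function $P$, are defined in
Section~\ref{S:lin}. They depend only on $Q$.

Let $\nu>1$, let $p$ be a smooth, positive, periodic function on $\RR$, and let
$\lambda_*(t)=t^\nu p(\log t)$. Following \eqref{formal2}, we set
\begin{equation}\label{star}
\sigma_*=-\int_t^\infty\frac1{\lambda_*^2},\quad
e_*=(2-c)\int_0^t\frac{(\lambda_*')^2}{\lambda_*},\quad
b_*=\lambda_*^2\lambda_*',\quad
r_*=\frac{\lambda_*^2}\kappa(\lambda_*'+e_*).
\end{equation}
These functions are equal to $t^{1-2\nu}$, $t^{\nu-1}$, $\omega$ and $\omega$ respectively,
times smooth functions of $\log t$ with the period of $p$. We call $\lambda_*$
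\emph{admissible} if
\[
e_*\ge K|\lambda_*'|,\qquad\text{where } K=1+8\kappa\|P\|_{L^\infty}.
\]
In that case
\begin{equation}\label{adm}
r_*\approx\omega,\qquad \|P\|_{L^\infty}|b_*|\le\tfrac18r_* .
\end{equation}

\begin{lemma}[Admissible laws]\label{L:adm}
There is $\nu_*>1$ such that $t^\nu$ is admissible for $1<\nu<\nu_*$. For any $\nu>1$ and
$\delta>0$, there is an admissible $\lambda_*$ with $|p-1|\le\delta/2$.
\end{lemma}

\begin{proof}
If $p=1$, then $e_*/\lambda_*'=(2-c)\nu/(\nu-1)$, which tends to infinity as
$\nu\downarrow1$. For the second claim, take $p(\theta)=1+\frac N\Omega\sin(\Omega\theta)$
and $g(\theta)=\nu p(\theta)+N\cos(\Omega\theta)$. With $\theta=\log t$,
\[
t^{1-\nu}\lambda_*'=g(\theta),\qquad
t^{1-\nu}e_*=(2-c)\int_0^\infty e^{-(\nu-1)\xi}\,\frac{g^2}p(\theta-\xi)\,d\xi .
\]
As $\Omega\to\infty$, we have $\sup|g|\to\nu+N$, and the second quantity converges to
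$\frac{2-c}{\nu-1}(\nu^2+\frac12N^2)$, uniformly in $\theta$. Choose $N$ so that this limit
exceeds $K(\nu+N)$, and then take $\Omega$ large.
\end{proof}

From now on, an admissible $\lambda_*$ is fixed. Since $\sigma_*$ is a diffeomorphism from
$(0,\infty)$ onto $(-\infty,0)$, we may define $h_*$ on $(-\infty,0)$ by
\[
h_*(\sigma_*(t))=\lambda_*^{-\frac32}(t)\,r_*(t).
\]
Then $h_*(x_1)$ is the product of $|x_1|^{-a}$ and a smooth, positive, periodic function
of $\log|x_1|$, where
\[
a=\frac{3\nu-2}{4\nu-2}\in\Big(\frac12,\frac34\Big).
\]
Fix a smooth, positive, radial function $\phi$ on $\RR^2$, equal to $1$ for $|x'|\le1$ and
to $|x'|^{-2}$ for $|x'|\ge2$. For $x_0\ge1$, the tail is
\begin{equation}\label{q0}
q_0(x)=h_*\Big(-\sqrt{x_0^2+x_1^2}\Big)\phi(x'),\qquad\text{so that}\quad
\|q_0\|_{H^1}\lesssim x_0^{\frac12-a}.
\end{equation}
Let $S$ be the algebra of smooth functions $m$ that do not depend on $x'$ for $|x'|\le1$,
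and such that $\langle x_1\rangle^j\partial_1^j\partial_{x'}^\alpha m$ is bounded for all
$j$ and $\alpha$.

\begin{lemma}[Evolution of the tail]\label{L:tail}
For any $k\ge1$, there is a polynomial $m(t)$ with coefficients in $S$ such that
$q=q_0(1+tm)$ satisfies, for $0\le t\le t_0$,
\begin{equation}\label{qerr}
\tfrac12q_0\le q\le2q_0,\qquad \|q\|_{H^1}\le2\|q_0\|_{H^1},\qquad
\big\|\partial_tq+\partial_1(\Delta q+f(q))\big\|_{H^1}\lesssim_kt^k .
\end{equation}
\end{lemma}

\begin{proof}
The functions $\nabla q_0/q_0$ and $q_0^{4/3}$ belong to $S$. Hence the space $q_0S$, which
is contained in $H^1$, is stable under differentiation. Let $q=\sum_{j\le k}t^jq_j$ with
$q_j\in q_0S$. The coefficient $f_j$ of $t^j$ in the Taylor expansion of
$f(q)=q_0^{7/3}(q/q_0)^{7/3}$ belongs to $q_0S$ and depends only on $q_0,\dots,q_j$. We
define $q_{j+1}$ inductively by $(j+1)q_{j+1}=-\partial_1(\Delta q_j+f_j)$. For $t_0$ small
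the first two bounds hold. The error is then a smooth function of $t\in[0,t_0]$ with
values in $H^1$, and it vanishes to order $k$ at $t=0$.
\end{proof}

\section{Decomposition around the soliton}

\subsection{Structure of the linearized operator}\label{S:lin}
The following facts are classical; see \cite{W83,W85,Kw,CGNT}.

\begin{lemma}\label{L:L}
\begin{enumerate}
\item The function $Q$ is smooth, and $|\partial^\alpha Q|\le C_\alpha Q\le C_\alpha'e^{-|y|}$
for all $\alpha$. Moreover, $L\Lambda Q=-2Q$, $(Q,\Lambda Q)=0$ and $\int f(Q)=\int Q$.
\item The operator $L$ is self-adjoint, its essential spectrum is $[1,\infty)$, and its
kernel is spanned by the components of $\nabla Q$.
\item There is $\mu>0$ such that for all $v\in H^1$,
\[
(Lv,v)\ge\mu\|v\|_{H^1}^2-\mu^{-1}\big[(v,Q)^2+(v,\Lambda Q)^2+|(v,\nabla Q)|^2\big].
\]
\end{enumerate}
\end{lemma}

The bound on $\partial^\alpha Q$ follows from Harnack's inequality and interior elliptic
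estimates. For (3), recall that $L\ge0$ on $Q^\perp$. If $v\perp Q$ and $(Lv,v)=0$, then
$Lv\in\RR Q$, so that $v$ is a combination of $\Lambda Q$ and the components of $\nabla Q$.
The usual compactness argument gives the inequality.

Let $\varrho=1+|y'|+y_1^+$. For $j\ge0$, let $\cZ_j$ be the Fr\'echet space of smooth
functions $v$ such that
\[
|\partial^\alpha v(y)|\le C_{\alpha,J}\,\langle y_1^-\rangle^j\varrho^{-J}
\qquad\text{for all $\alpha$ and $J$}.
\]
Note that $\Lambda$ maps $\cZ_j$ into $\cZ_{j+1}$.

\begin{lemma}[Inversion of $\partial_1L$]\label{L:inv}
There is a continuous linear map $g\mapsto v$ from $\{g\in\cZ_j:(g,Q)=0\}$ into
$\cZ_{j+1}$ such that $\partial_1Lv=g$.
\end{lemma}

\begin{proof}
The function $g_1=-\int_{y_1}^\infty g$ belongs to $\cZ_{j+1}$, and $(g_1,\partial_1Q)=0$.
The kernel of $(1-\Delta)^{-1}$ is integrable and decays exponentially, so
$v_1=(1-\Delta)^{-1}g_1\in\cZ_{j+1}$. The Schwartz function $f'(Q)v_1$ is orthogonal to
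$\partial_2Q$ and $\partial_3Q$ by symmetry, and
\[
(f'(Q)v_1,\partial_1Q)=(v_1,(1-\Delta)\partial_1Q)=(g_1,\partial_1Q)=0 .
\]
Let $v_2\in H^2$ be the solution of $Lv_2=f'(Q)v_1$ orthogonal to $\ker L$. It is a
Schwartz function because $v_2=(1-\Delta)^{-1}[f'(Q)(v_1+v_2)]$. Then $v=v_1+v_2$ satisfies
$Lv=g_1$.
\end{proof}

We apply this construction to $g=-\Lambda Q$. Set
\[
G=\int_{y_1}^\infty\Lambda Q,\qquad G_\infty(y')=\int_\RR\Lambda Q\,dy_1,\qquad
P_\infty=(1-\Delta_{y'})^{-1}G_\infty .
\]
We obtain a function $P$ with $LP=G$, which differs from $(1-\Delta)^{-1}G$ by a Schwartz
function. Thus $P\in\cZ_0$, $\partial_1P$ is a Schwartz function, $\Lambda P\in\cZ_0$, and
$P\to P_\infty$ as $y_1\to-\infty$. Let also $R$ be the radial Schwartz function such that
$LR=f'(Q)$. From $L\Lambda Q=-2Q$ and $\partial_1G=-\Lambda Q$, we get
\begin{equation}\label{PQ}
(P,Q)=-\tfrac12(G,\Lambda Q)=-m_0,\qquad
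(R,Q)=-\tfrac12(f'(Q),\Lambda Q)=-\tfrac14\textstyle\int Q,
\end{equation}
where $m_0=\frac14\int_{\RR^2}G_\infty^2$. We have $m_0>0$ since
$G_\infty(0)=\frac12\int Q(y_1,0)\,dy_1>0$. Define
\begin{equation}\label{ckappa}
c=\frac1{2m_0}\int_{\RR^2}P_\infty G_\infty,\qquad \kappa=\frac3{4m_0}\int Q .
\end{equation}
Plancherel's theorem shows that $0<c<2$.

\subsection{Profiles of arbitrary order}
The profiles depend on $\mathbf p=(t,\lambda,\sigma,b)$. We set
\[
z=\Big(\log\frac\lambda{\lambda_*(t)},\ \log\frac\sigma{\sigma_*(t)},\
\frac{b-b_*(t)}\omega\Big),\qquad \cO=\{\mathbf p:\ 0<t\le t_0,\ |z|<2z_0\},
\]
and we introduce the rescaled tail
\[
F(\mathbf p,y)=\lambda^{\frac32}q(t,\sigma+\lambda y_1,\lambda y'),\qquad
r=F(\mathbf p,0),\qquad r_1=\partial_1F(\mathbf p,0).
\]
On $\cO$, we have $\lambda^3/t\approx\lambda/|\sigma|\approx\omega$, $|b|\lesssim\omega$ and
$|\sigma|\approx t^{1-2\nu}$. By \eqref{q0} and Lemma~\ref{L:tail},
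\begin{equation}\label{rr1}
r=\lambda^{\frac32}h_*(\sigma)+O_k(t\omega),\qquad
r_1=\lambda^{\frac52}h_*'(\sigma)+O_k(t\omega^2).
\end{equation}
In view of \eqref{adm}, we can fix $z_0>0$, depending only on $\lambda_*$, so that on $\cO$
\begin{equation}\label{dom}
r\approx\omega,\qquad \|P\|_{L^\infty}|b|\le\tfrac14r .
\end{equation}

The letter $\DD$ stands for any of the vector fields $t\partial_t$,
$\lambda\partial_\lambda$, $\sigma\partial_\sigma$, $\omega\partial_b$. Let $\cP$ be the
algebra of functions on $\cO$ that are bounded together with all their $\DD$-derivatives.
For a function of $(\mathbf p,y)$, the notation $v\in\cZ_j$ now means that $v$ and each of
its $\DD$-derivatives stay in a bounded set of $\cZ_j$. Given $B\in\omega^2\cP$, let
\[
\cX_B=\lambda^3\partial_t+b\lambda\partial_\lambda+\lambda\partial_\sigma+B\partial_b .
\]
This is the derivative in $s$ along the system $\lambda_s=b\lambda$, $\sigma_s=\lambda$,
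$b_s=B$. It is a combination of the fields $\DD$ with coefficients in $\omega\cP$, so it
maps $\omega^i\cZ_j$ into $\omega^{i+1}\cZ_j$.

Let $\BB=\{|y|\le2\omega^{-3/10}\}$ and $\chi(t,y)=\chi_0(\omega^{3/10}y)$, where $\chi_0$
is a smooth radial cut-off, equal to $1$ for $|y|\le1$ and supported in $|y|<2$. On $\BB$,
we have $\lambda|y|\le1$. Hence $F$ does not depend on $y'$ there, and
\begin{equation}\label{Fball}
|\DD^\beta\partial_1^jF|\lesssim_k\omega^{1+j},\qquad
F=r+O_k(\omega^{\frac{17}{10}})\qquad\text{on }\BB .
\end{equation}
We look for an approximate solution close to $Q+F+V$. The relevant error is
\begin{gather*}
\cE(V,B)=\cX_BV-\partial_1LV-b\Lambda(Q+V)+\partial_1N(V),\\
N(V)=\chi\big[f(Q+F+V)-f(F)-f(Q)-f'(Q)V\big].
\end{gather*}

\begin{proposition}\label{P:prof}
Let $k\ge1$ and $V_0=bP+rR$. For $t_0$ small, there exist $B\in\omega^2\cP$ and
$V=V_0+V_1+\dots+V_k$, with $V_j\in\omega^{j+1}\cZ_{2j}$, such that
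\[
\cE(V,B)\in\omega^{k+2}\cZ_{2k+1}.
\]
Moreover,
\begin{equation}\label{B}
B=cb^2+\kappa\Big(\lambda^{\frac52}h_*'(\sigma)-\frac12b\lambda^{\frac32}h_*(\sigma)\Big)
+O_k(t^{\frac12}\omega^2).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. Positivity.} We say that a positive function $g$ on $\BB$ is \emph{regular}
if $|\DD^\beta\partial^\alpha g|\lesssim_kg$ for all $\alpha,\beta$. Powers of regular
functions are regular. So are their combinations with nonnegative coefficients, with
constants that do not depend on the coefficients. By Lemma~\ref{L:L}, \eqref{dom} and
\eqref{Fball}, $Q$ and $F$ are regular.

Suppose that $V_1,\dots,V_j$ are as in the statement. On $\BB$, $V_i$ and all its
derivatives are $O_k(\omega^{1+2i/5})$. We have $|bP|\le r/4$ by \eqref{dom}. We also have
$|rR|\le(r+Q)/4$, because $R$ tends to $0$ at infinity and $r$ is small. Therefore, if $v$
is a convex combination of $0$ and of the partial sums $V_0+\dots+V_i$, then
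\[
Q+F+v\ge\tfrac14(Q+F)\qquad\text{on }\BB .
\]
All the derivatives of $v$ are $O_k(\omega)$, so $Q+F+v$ is regular. Since
\[
f'(Q+F+v)-f'(Q)=(F+v)\int_0^1f''\big((1-\theta)Q+\theta(Q+F+v)\big)\,d\theta,
\]
we conclude that
\begin{equation}\label{key}
\big|\DD^\beta\partial^\alpha\big[f'(Q+F+v)-f'(Q)\big]\big|\lesssim_k\omega
\qquad\text{on }\BB .
\end{equation}

\emph{Step 2. The first error.} By Taylor's formula,
\[
\Gamma:=f(Q+F)-f(F)-f(Q)-f'(Q)F
=F^2Q\int_0^1\!\!\int_0^1(1-\theta)f'''(\theta F+\theta'Q)\,d\theta'd\theta .
\]
The function $f'''(\theta F+\theta'Q)$ and its derivatives are
$O_k((\theta'Q)^{-2/3})$. Hence $\Gamma$ and its derivatives are $O_k(\omega^2Q^{1/3})$ on
$\BB$. Now write
\begin{align*}
N(V_0)-rf'(Q)&=\chi\Gamma+\chi f'(Q)(F-r)-(1-\chi)rf'(Q)\\
&\quad+\chi V_0\int_0^1\big[f'(Q+F+\theta V_0)-f'(Q)\big]d\theta .
\end{align*}
By \eqref{Fball} and \eqref{key}, each term belongs to $\omega^2\cZ_0$. The equations of
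$P$ and $R$ then give
\begin{equation}\label{E0}
\cE_0:=\cE(V_0,0)=(\cX_0r)R-b\Lambda V_0+\partial_1\big[N(V_0)-rf'(Q)\big]\in\omega^2\cZ_0 .
\end{equation}

\emph{Step 3. Induction.} Let $V^j=V_0+\dots+V_j$ and $B^j=B_1+\dots+B_j$, with $B^0=0$.
Assume that $\cE_j=\cE(V^j,B^j)\in\omega^{j+2}\cZ_{2j+1}$. Set
\[
B_{j+1}=m_0^{-1}(\cE_j,Q)\in\omega^{j+2}\cP .
\]
By \eqref{PQ}, $\cE_j+B_{j+1}P$ is orthogonal to $Q$. Lemma~\ref{L:inv} provides
$V_{j+1}\in\omega^{j+2}\cZ_{2j+2}$ such that $\partial_1LV_{j+1}=\cE_j+B_{j+1}P$. The new
error is
\[
\cE_{j+1}=B_{j+1}(\partial_bV^j-P)+\cX_{B^{j+1}}V_{j+1}-b\Lambda V_{j+1}
+\partial_1\big[N(V^{j+1})-N(V^j)\big].
\]
We have $\partial_bV^j-P\in\omega\cZ_{2j}$. By \eqref{key},
\[
N(V^{j+1})-N(V^j)=\chi V_{j+1}\int_0^1\big[f'(Q+F+V^j+\theta V_{j+1})-f'(Q)\big]d\theta
\in\omega^{j+3}\cZ_{2j+2}.
\]
Thus $\cE_{j+1}\in\omega^{j+3}\cZ_{2j+3}$, and the induction proceeds up to $j=k$.

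\emph{Step 4. Computation of $B$.} We have $m_0B=(\cE_0,Q)+O_k(\omega^3)$. Let $U=r+V_0$.
Since $f''$ is H\"older continuous with exponent $\frac13$, for $|y|\le\omega^{-3/10}$,
\[
N(V_0)-rf'(Q)=r_1y_1f'(Q)+\tfrac12f''(Q)U^2+O_k(\omega^{\frac73}\langle y\rangle^2).
\]
The other values of $y$ contribute $O_k(\omega^3)$ to $(\cE_0,Q)$. Using \eqref{E0},
\eqref{PQ} and $(y_1f'(Q),\partial_1Q)=-\int Q$, we find
\begin{equation}\label{proj}
(\cE_0,Q)=\Big(r_1-\frac14\cX_0r\Big)\int Q+b(V_0,\Lambda Q)
-\frac12\big(f''(Q)\partial_1Q,U^2\big)+O_k(\omega^{\frac73}).
\end{equation}
To compute the quadratic term, note that $LU=r+bG$. Differentiating this equation gives
$f''(Q)\partial_1Q\,U=L\partial_1U+b\Lambda Q$. Since $\partial_1U$ is a Schwartz function,
\[
\big(f''(Q)\partial_1Q,U^2\big)=(\partial_1V_0,r+bG)+b(\Lambda Q,V_0)+br\int\Lambda Q .
\]
Integrating in $y_1$, we get
\[
\int\partial_1V_0=-b\int_{\RR^2}P_\infty=-b\int\Lambda Q,\qquad
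(\partial_1V_0,G)=(V_0,\Lambda Q)-b\int_{\RR^2}P_\infty G_\infty .
\]
Hence $(f''(Q)\partial_1Q,U^2)=2b(V_0,\Lambda Q)-2cm_0b^2$. Finally,
$\cX_0r=\frac32br+r_1+O_k(t\omega^2)$ and $\omega^{1/3}\le t^{1/2}$. Inserting all this in
\eqref{proj}, we obtain $B=cb^2+\kappa(r_1-\frac12br)+O_k(t^{1/2}\omega^2)$. Together with
\eqref{rr1}, this is \eqref{B}.
\end{proof}

\subsection{The approximate solution}
The error will be measured with the weight
\[
\psi(t,y)=\exp\Big(-\int_0^{\omega^{1/4}y_1^-}\frac{\xi^3}{1+\xi^3}\,d\xi\Big),\qquad
\|v\|_\psi^2=\int\psi\,(|\nabla v|^2+v^2).
\]
Primes on $\psi$ denote derivatives in $y_1$. The weight is of class $C^3$, it equals $1$
for $y_1\ge0$, and
\begin{equation}\label{psi1}
\psi'=\frac{\omega\,(y_1^-)^3}{1+\omega^{3/4}(y_1^-)^3}\,\psi,\qquad
0\le1-\psi\le\omega y_1^4,\qquad
e^{-\omega^{1/4}y_1^-}\le\psi\lesssim e^{-\omega^{1/4}y_1^-}.
\end{equation}
For $y_1<0$, differentiation gives
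$|\psi'''|+(\psi'')^2/\psi'\lesssim(y_1^{-2}+\omega^{1/2})\psi'$. Separating large and
bounded values of $y_1$, we deduce
\begin{equation}\label{psi2}
|\psi'''|+\frac{(\psi'')^2}{\psi'}\le\frac{\psi'}{100}+C\omega\psi,\qquad
\int_{-\infty}^{-1}\frac{\psi^2}{\psi'}\,dy_1\lesssim\frac1\omega .
\end{equation}
Quotients by $\psi'$ are taken to be zero for $y_1\ge0$.

With $V$ and $B$ given by Proposition~\ref{P:prof}, we define
\[
\tV=\chi V,\qquad W=Q+F+\tV,\qquad
\Psi=\cX_BW+\partial_1\big(\Delta W-W+f(W)\big)-b\Lambda W .
\]

\begin{lemma}\label{L:W}
Given $M$, one can choose $k$ and then $t_0$ so that the following holds on $\cO$.
\begin{enumerate}
\item $\|\Psi\|_\psi\le\omega\,t^{M+1}$.
\item The functions $\tV$, $y\cdot\nabla\tV$, $\DD\tV$ and their gradients are
$O(\omega\varrho^{-2})$. Moreover, $\|\tV\|_{H^1}\lesssim\omega^{17/20}$ and
$|(\partial_b\tV,Q)+m_0|\le m_0/2$.
\item $|W-Q|\lesssim\min(\omega\langle y\rangle,\lambda^{3/2})$.
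\item If $y_1\le|\sigma|/(2\lambda)$, then $|\partial_1F|\le\omega$. Otherwise,
$|\partial_1F|\,|W|^{1/3}\le\omega$ and $|\partial_1F|\le1$.
\end{enumerate}
In agreement with our conventions, the constants do not depend on $x_0$, $M$ or $k$.
\end{lemma}

\begin{proof}
We begin with (2). The pointwise bounds hold for $\chi V_0$, because $P$ and $\Lambda P$
belong to $\cZ_0$ and $|r|+|\DD r|\lesssim\omega$. The contribution of $\chi(V-V_0)$ is
$O_k(\omega^{11/10}\varrho^{-2})$, where we have allowed a factor $\omega^{-3/10}$ for the
multiplication by $y$. It is therefore at most $\omega\varrho^{-2}$ for $t_0$ small. The
last two claims follow from $|y_1|\le2\omega^{-3/10}$ on $\BB$ and from \eqref{PQ}.

If $y_1\le|\sigma|/(2\lambda)$, then $x_1\le\sigma/2$, so that $F\lesssim\omega$ and
$|\partial_1F|\lesssim_k\omega^2$. Otherwise, $\omega y_1\gtrsim1$,
$|W|+F\lesssim\lambda^{3/2}$ and $|\partial_1F|\lesssim_k\lambda^{5/2}$. Since
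$\lambda^3\approx t\omega$ and $\omega\lesssim\lambda^{3/2}$, this proves (3) and (4).

We turn to (1). We have $\lambda\partial_\lambda F=\Lambda F$ and
$\lambda\partial_\sigma F=\partial_1F$. Hence $\Psi=\Psi_0+\Psi_1$, where $\Psi_0$ is
$\lambda^{9/2}$ times the error in \eqref{qerr}, written in the variable $y$, and
\[
\Psi_1=\cX_B\tV-\partial_1L\tV-b\Lambda(Q+\tV)
+\partial_1\big[f(Q+F+\tV)-f(F)-f(Q)-f'(Q)\tV\big].
\]
First, $\|\Psi_0\|_{H^1}\lesssim_kt^k$. Second, in the region $|y|\le\omega^{-3/10}$ we
have $\Psi_1=\cE(V,B)$, and its $H^1$ norm there is $O_k(\omega^{2k/5})$. Third, the
H\"older continuity of $f''$ shows that, on all of $\RR^3$ and for any $J$,
\[
|\Psi_1|+|\nabla\Psi_1|\lesssim_k
\langle y\rangle\big(e^{-|y|}+\mathbf 1_\BB\,\varrho^{-J}\big)^{\frac13}.
\]
Let $|y|\ge\omega^{-3/10}$. Either $y_1\ge-|y|/2$, and then $\varrho\gtrsim|y|$; or
$y_1\le-|y|/2$, and then $\psi\lesssim\exp(-\frac12\omega^{-1/20})$. The contribution of
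this region to $\|\Psi_1\|_\psi$ is thus smaller than any power of $t$. It remains to take
$k$ large.
\end{proof}

\subsection{The system of parameters}
Consider the differential system
\begin{equation}\label{ODE}
\lambda_t=\frac b{\lambda^2},\qquad\sigma_t=\frac1{\lambda^2},\qquad
b_t=\frac{B(\mathbf p)}{\lambda^3}.
\end{equation}

\begin{lemma}\label{L:ODE}
In the variable $z$, the system \eqref{ODE} reads $tz_t=\mathbf F(t,z)$, with
$|\nabla_z\mathbf F|\lesssim1$ for $|z|\le z_0$. For $t_0$ small, it has a solution
$\bar z$ on $(0,t_0]$ such that $|\bar z|\le z_0/2$ and $\bar z(t)\to0$ as $t\downarrow0$.
\end{lemma}

\begin{proof}
If we drop the remainder in \eqref{B}, then \eqref{ODE} is the system \eqref{formal} with
$h=h_*$. By \eqref{formal2} and \eqref{star}, $(\lambda_*,\sigma_*,b_*)$ solves that
system. Consequently,
\[
\mathbf F(t,z)=\mathbf F_0(\log t,z)+\mathbf F_1(t,z),
\]
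where $\mathbf F_0$ is smooth, periodic in its first variable, determined by $\lambda_*$,
and zero for $z=0$. Proposition~\ref{P:prof} gives $|\mathbf F_1|\lesssim_kt^{1/2}$ and
$|\nabla_z^2\mathbf F_1|\lesssim_k1$. By interpolation,
$|\nabla_z\mathbf F_1|\lesssim_kt^{1/4}$ for $|z|\le z_0$. This proves the first claim.

By Floquet's theorem, a linear change of $z$, periodic in $\log t$, turns
$\nabla_z\mathbf F_0(\log t,0)$ into a constant matrix $\mathbf A$. Choose
$\gamma\in(0,\frac12)$ that is not the real part of an eigenvalue of $\mathbf A$. Consider
the continuous functions on $(0,t_0]$ with the norm $\sup t^{-\gamma}|z(t)|$. On this
space, $t\partial_t-\mathbf A$ has a right inverse, bounded independently of $t_0$: one
integrates from $0$ in the spectral subspace where the real part is less than $\gamma$,
and from $t_0$ in the complementary one. On the unit ball, the remaining terms are
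$O_k(t^{2\gamma}+t^{1/2})$, and their Lipschitz constant is $O_k(t^\gamma+t^{1/4})$. The
contraction principle applies for $t_0$ small.
\end{proof}

We fix such a solution, and denote by
$\bar{\mathbf p}(t)=(t,\bar\lambda,\bar\sigma,\bar b)$ the corresponding parameters. When
$t_0$ is decreased, we restrict it to the smaller interval.

\subsection{Modulation and bootstrap estimates}
We decompose a solution of \eqref{ZK} as
\begin{equation}\label{dec}
\lambda^{\frac32}u(t,\sigma+\lambda y_1,\lambda y')=W(\mathbf p(t),y)+\eps(t,y),\qquad
(\eps,Q)=(\eps,\Lambda Q)=(\eps,\partial_1Q)=0 .
\end{equation}
Let $\cN=\|\eps\|_\psi$ and $M\ge9\nu$. The bootstrap assumptions are
\begin{equation}\label{BS}\tag{BS}
|z|\le z_0,\qquad \cN\le t^M,\qquad \|\eps\|_{H^1}\le\alpha^*,
\end{equation}
where $\alpha^*\le1$. They imply $\cN\le\omega^3$. We set
\begin{gather*}
m_1=\frac{\lambda_s}\lambda-b,\qquad m_2=\frac{\sigma_s}\lambda-1,\qquad m_3=b_s-B,\\
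n=f(W+\eps)-f(W),\qquad n_2=n-f'(W)\eps,\qquad A=-\Delta\eps+\eps-n .
\end{gather*}
The left-hand side $w$ of \eqref{dec} satisfies
$w_s=\partial_1(-\Delta w+w-f(w))+\frac{\lambda_s}\lambda\Lambda w+m_2\partial_1w$. We also
have
$W_s=\cX_BW+m_1\lambda\partial_\lambda W+m_2\lambda\partial_\sigma W+m_3\partial_bW$. By
the definition of $\Psi$,
\begin{equation}\label{eqeps}
\eps_s=\partial_1A+\frac{\lambda_s}\lambda\Lambda\eps+m_2\partial_1\eps
+m_1Y_1+m_2Y_2-m_3Y_3-\Psi,
\end{equation}
where the contributions of $F$ to the $Y_i$ have cancelled:
\[
Y_1=\Lambda(Q+\tV)-\lambda\partial_\lambda\tV,\qquad
Y_2=\partial_1(Q+\tV)-\lambda\partial_\sigma\tV,\qquad Y_3=\partial_b\tV .
\]
By Lemma~\ref{L:W},
\begin{equation}\label{Y}
Y_1-\Lambda Q,\quad Y_2-\partial_1Q,\quad \omega Y_3\quad
\text{and their gradients are }O(\omega\varrho^{-2}).
\end{equation}

Let us collect some bounds on the nonlinear terms. Pointwise,
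\begin{equation}\label{nn}
|n|\lesssim|W|^{\frac43}|\eps|+|\eps|^{\frac73},\qquad
|n_2|\lesssim|W|^{\frac13}\eps^2+|\eps|^{\frac73}.
\end{equation}
Let $\cK^2=\int\psi'(|\nabla\eps|^2+\eps^2)$. By \eqref{psi1} and \eqref{psi2},
$\|\sqrt\psi\,\eps\|_{H^1}\lesssim\cN$ and
$\|\sqrt{\psi'}\,\eps\|_{H^1}^2\lesssim\cK^2+\omega\cN^2$. For $2\le\gamma\le6$, H\"older's
inequality gives
$\int\psi|\eps|^\gamma\le\|\eps\|_{L^\gamma}^{\gamma-2}\|\sqrt\psi\,\eps\|_{L^\gamma}^2$,
and the same with $\psi'$. By the Sobolev embedding and \eqref{BS},
\begin{equation}\label{sob}
\int\psi|\eps|^\gamma\lesssim(\alpha^*)^{\gamma-2}\cN^2,\qquad
\int\psi'|\eps|^\gamma\lesssim(\alpha^*)^{\gamma-2}(\cK^2+\omega\cN^2).
\end{equation}
Finally, $|f'(W)-f'(Q)|\lesssim\omega\langle y\rangle$ and $\psi\ge e^{-|y|/4}$, so that
\begin{equation}\label{loc}
\int e^{-\frac{|y|}2}|n-f'(Q)\eps|\lesssim\omega\cN+\cN^2\lesssim\omega\cN .
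\end{equation}

\begin{lemma}[Modulation estimates]\label{L:mod}
If \eqref{dec} and \eqref{BS} hold at some time, then the decomposition \eqref{dec} extends
to nearby times, with $C^1$ parameters. As long as \eqref{BS} holds,
\begin{equation}\label{mod}
|m_1|+|m_2|+\omega^{-1}|m_3|\lesssim\cN+t^{M+1}.
\end{equation}
\end{lemma}

\begin{proof}
For fixed $u$ and $t$, the fields $\lambda\partial_\lambda$, $\lambda\partial_\sigma$ and
$\partial_b$ applied to $\eps$ give $Y_1+\Lambda\eps$, $Y_2+\partial_1\eps$ and $-Y_3$.
The functions $\Lambda Q$, $\partial_1Q$ and $Q$ are mutually orthogonal, and
$|(Y_3,Q)|\ge m_0/2$. By \eqref{Y}, the Jacobian matrix of the three orthogonality
conditions is therefore an invertible triangular matrix, up to $O(\omega)$. Since
$u\in C^1(H^{-2})$, the first claim follows from the implicit function theorem.

Now take the scalar product of \eqref{eqeps} with $\Lambda Q$ and with $\partial_1Q$. Using
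\eqref{Y}, \eqref{loc} and Lemma~\ref{L:W}, we obtain
\[
|m_1|+|m_2|\lesssim\cN+|m_3|+\omega(|m_1|+|m_2|)+\omega t^{M+1}.
\]
Next, take the scalar product with $Q$. Since $L\partial_1Q=0$, \eqref{loc} gives
$|(\partial_1A,Q)|\lesssim\omega\cN$. Moreover, $(Y_1,Q)$ and $(Y_2,Q)$ are $O(\omega)$.
Hence
\[
|m_3|\lesssim\omega\big(\cN+|m_1|+|m_2|+t^{M+1}\big).
\]
These two inequalities imply \eqref{mod}.
\end{proof}

\section{Energy estimates}
Assume \eqref{dec} and \eqref{BS} on a time interval. We define
\[
\cH=\int\psi\,\mathbf e,\qquad
\mathbf e=\frac12\big(|\nabla\eps|^2+\eps^2\big)
-\big[\Phi(W+\eps)-\Phi(W)-f(W)\eps\big].
\]

\begin{proposition}\label{P:en}
There exist $\alpha^*>0$ and $C_*>0$, depending only on $\lambda_*$, such that for $t_0$
small,
\begin{equation}\label{en}
\cH\approx\cN^2,\qquad t\,\frac{d\cH}{dt}\le C_*\big(\cH+t^{2M+2}\big).
\end{equation}
\end{proposition}

The differential inequality is meant in integrated form. The computations below are
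justified by mollification, as explained in Appendix~\ref{A}.

\begin{proof}
\emph{Coercivity.} We have
\[
\Big|\Phi(W+\eps)-\Phi(W)-f(W)\eps-\frac12f'(Q)\eps^2\Big|
\lesssim\lambda^{\frac32}\eps^2+|\eps|^3+|\eps|^{\frac{10}3}.
\]
Let $v=\sqrt\psi\,\eps$. By \eqref{sob} and $\psi'\le\omega^{1/4}\psi$,
\[
\cH=\tfrac12(Lv,v)+O\big((\omega^{\frac14}+\lambda^{\frac32}+\alpha^*)\cN^2\big),\qquad
\|v\|_{H^1}\approx\cN .
\]
By \eqref{dec} and \eqref{psi1}, the scalar products of $v$ with $Q$, $\Lambda Q$ and
$\partial_1Q$ are $O(\omega\cN)$. Those with $\partial_2Q$ and $\partial_3Q$ vanish by
symmetry. Lemma~\ref{L:L} gives $\cH\approx\cN^2$ for $\alpha^*$ small.

\emph{The time derivative.} Let
\[
d\cH[Y]=\int\psi\,(\nabla\eps\cdot\nabla Y+\eps Y-nY)=\int(\psi A-\psi'\partial_1\eps)\,Y .
\]
Then $\cH_s=d\cH[\eps_s]+\int\psi_s\mathbf e-\int\psi W_sn_2$. For any first order
derivative $\partial$, we have
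$\nabla\eps\cdot\nabla\partial\eps+(\eps-n)\partial\eps=\partial\mathbf e+n_2\partial W$.
Integrating by parts, we get
\begin{align*}
d\cH[\partial_1\eps]&=-\int\psi'\mathbf e+\int\psi\,n_2\,\partial_1W,\\
d\cH[\Lambda\eps]&=-\int(3\psi+y_1\psi')\mathbf e+\int\psi\,n_2\,y\cdot\nabla W
+\int\psi\Big(\frac52|\nabla\eps|^2+\frac32\eps^2-\frac32n\eps\Big).
\end{align*}
By \eqref{eqeps}, $\cH_s=\cH_{(1)}+\cH_{(2)}+\cH_{(3)}+\cH_{(4)}$, where
\begin{align*}
\cH_{(1)}&=d\cH[\partial_1A],\\
\cH_{(2)}&=m_1d\cH[Y_1]+m_2d\cH[Y_2]-m_3d\cH[Y_3]-d\cH[\Psi],\\
\cH_{(3)}&=\int\Big(\psi_s-\frac{\lambda_s}\lambda y_1\psi'-m_2\psi'\Big)\mathbf e
+\frac{\lambda_s}\lambda\int\psi\Big(\frac52|\nabla\eps|^2+\frac32\eps^2
-\frac32n\eps-3\mathbf e\Big),\\
\cH_{(4)}&=-\int\psi\,n_2\,\Upsilon,\qquad
\Upsilon=W_s-\frac{\lambda_s}\lambda y\cdot\nabla W-m_2\partial_1W .
\end{align*}
Note that $|\lambda_s/\lambda|+|m_2|\lesssim\omega$ and $|b_s|\lesssim\omega^2$, by
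\eqref{mod} and \eqref{B}.

\emph{Estimate of $\cH_{(1)}$.} Let $A_0=-\Delta\eps+\eps$, so that $A=A_0-n$. Then
\[
\cH_{(1)}=-\frac12\int\psi'A^2-\int\psi'\partial_1\eps\,\partial_1A_0
-\int(\psi'\partial_1^2\eps+\psi''\partial_1\eps)\,n .
\]
We use $A^2\ge\frac12A_0^2-n^2$ and the identities
\begin{align*}
\int\psi'A_0^2&=\int\psi'\big((\Delta\eps)^2+2|\nabla\eps|^2+\eps^2\big)-\int\psi'''\eps^2,\\
\int\psi'\partial_1\eps\,\partial_1A_0
&=\int\psi'\big(|\nabla\partial_1\eps|^2+(\partial_1\eps)^2\big)
-\frac12\int\psi'''(\partial_1\eps)^2 .
\end{align*}
Young's inequality then gives
\[
\cH_{(1)}\le-\frac14\cK^2+\frac32\int\psi'n^2
+\int\Big(|\psi'''|+\frac{(\psi'')^2}{\psi'}\Big)(|\nabla\eps|^2+\eps^2).
\]
By \eqref{psi1}, $\psi'Q^{8/3}\lesssim\omega\psi$. Thus \eqref{nn}, \eqref{sob} and
Lemma~\ref{L:W} yield
\[
\int\psi'n^2\lesssim\omega\cN^2+\big(\lambda^4+(\alpha^*)^{\frac83}\big)\cK^2 .
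\]
With \eqref{psi2}, and for $\alpha^*$ small, we conclude that
\begin{equation}\label{H1}
\cH_{(1)}\le-\tfrac18\cK^2+C\omega\cN^2 .
\end{equation}

\emph{Estimate of $\cH_{(2)}$.} First let $Y=\Lambda Q$ or $Y=\partial_1Q$. Then
$(\eps,LY)=0$ by \eqref{dec}. In $d\cH[Y]$, replace $n$ by $f'(Q)\eps$ using \eqref{loc},
and then $\psi$ by $1$ using \eqref{psi1}. This gives $|d\cH[Y]|\lesssim\omega\cN$.

Next let $Y$ satisfy $|Y|+|\nabla Y|\lesssim\varrho^{-2}$. Such a function need not decay
as $y_1\to-\infty$. We apply the Cauchy--Schwarz inequality with the weight $\psi$ for
$y_1\ge-1$, and with the weight $\psi'$ for $y_1\le-1$. By \eqref{psi2} and \eqref{sob},
\[
|d\cH[Y]|\lesssim\int\psi\varrho^{-2}(|\nabla\eps|+|\eps|)+\int\psi|\eps|^{\frac73}
\lesssim\cN+\omega^{-\frac12}\cK .
\]
Finally, $\int\psi n^2\lesssim\cN^2$, so that
$|d\cH[\Psi]|\lesssim\cN\|\Psi\|_\psi\le\omega t^{M+1}\cN$. In view of \eqref{Y} and
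\eqref{mod}, we obtain
\begin{equation}\label{H2}
|\cH_{(2)}|\le C(\cN+t^{M+1})\big(\omega\cN+\omega^{\frac12}\cK\big)
\le\tfrac1{16}\cK^2+C\omega\big(\cN^2+t^{2M+2}\big).
\end{equation}

\emph{Estimate of $\cH_{(3)}$.} We have
$|\mathbf e|+|n\eps|\lesssim|\nabla\eps|^2+\eps^2+|\eps|^{10/3}$. Moreover,
$\psi_s=\frac{\omega_s}{4\omega}y_1\psi'$ and $|\omega_s|\lesssim\omega^2$. Hence, by
\eqref{sob},
\[
|\cH_{(3)}|\lesssim\omega\cN^2+\omega\int|y_1|\psi'|\mathbf e| .
\]
The part of the last term where $|y_1|\le\omega^{-1/2}$ is
$O(\omega^{1/2}(\cK^2+\omega\cN^2))$. In the other part, $|y_1|\psi'$ is smaller than any
power of $t$ by \eqref{psi1}, while $\int|\mathbf e|\lesssim1$ by \eqref{BS}. Thus
\begin{equation}\label{H3}
|\cH_{(3)}|\le\tfrac1{16}\cK^2+C\omega\big(\cN^2+t^{2M+2}\big).
\end{equation}

\emph{Estimate of $\cH_{(4)}$.} Since
$F_s=\lambda^{9/2}\partial_tq+\frac{\lambda_s}\lambda\Lambda F+(1+m_2)\partial_1F$, we have
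\[
\Upsilon=\partial_1F+\lambda^{\frac92}\partial_tq+\frac32\frac{\lambda_s}\lambda F+\tV_s
-\Big(\frac{\lambda_s}\lambda y\cdot\nabla+m_2\partial_1\Big)(Q+\tV)
=\partial_1F+O(\omega),
\]
uniformly in $y$. By \eqref{nn} and \eqref{sob}, $\int\psi|n_2|\lesssim\cN^2$. By
Lemma~\ref{L:W}(4), it remains to consider $\partial_1F$ in the region
$y_1>|\sigma|/(2\lambda)$. There $\psi=1$ and
$|n_2\,\partial_1F|\lesssim\omega\eps^2+|\sqrt\psi\,\eps|^{7/3}$. Since $\cN\le\omega^3$,
\begin{equation}\label{H4}
|\cH_{(4)}|\lesssim\omega\cN^2+\cN^{\frac73}\lesssim\omega\cN^2 .
\end{equation}

The sum of \eqref{H1}--\eqref{H4} gives $\cH_s\le C\omega(\cN^2+t^{2M+2})$. Since
$\partial_s=\lambda^3\partial_t$ and $\lambda^3\approx t\omega$, the proof is complete.
\end{proof}

\section{Construction of blowing up solutions}
For $\tau\in(0,t_0)$, let $u_\tau$ be the solution of \eqref{ZK} that satisfies \eqref{dec}
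at the time $\tau$ with $\mathbf p(\tau)=\bar{\mathbf p}(\tau)$ and $\eps(\tau)=0$. We set
\[
\bar Q(t,x)=\bar\lambda^{-\frac32}(t)\,
Q\Big(\frac{x_1-\bar\sigma(t)}{\bar\lambda(t)},\frac{x'}{\bar\lambda(t)}\Big).
\]

\begin{proposition}\label{P:unif}
Let $\delta>0$. There exist $x_0$, $M$, $k$ and $t_0$ such that, for every
$\tau\in(0,t_0)$, the solution $u_\tau$ exists on $[\tau,t_0]$ and satisfies
\begin{equation}\label{unif}
\|u_\tau(t)-\bar Q(t)\|_{H^1}\le\delta\qquad\text{for all }t\in[\tau,t_0].
\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{L:mod}, \eqref{dec} and \eqref{BS} hold on some interval $[\tau,t^*]$ with
$\tau<t^*\le t_0$. We show that on any such interval the three bounds in \eqref{BS} are
strictly improved.

\emph{Closing the bound on $\cN$.} Take $M\ge C_*$. Since $\cH(\tau)=0$, \eqref{en} gives
\[
\cH(t)\le C_*t^{C_*}\int_\tau^t\xi^{2M+1-C_*}\,d\xi\le t^{2M+2}.
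\]
Hence $\cN\lesssim t^{M+1}$, and $\cN\le\frac12t^M$ for $t_0$ small.

\emph{Closing the bound on $z$.} By \eqref{mod}, $tz_t=\mathbf F(t,z)+O(t^M/\omega)$. By
Lemma~\ref{L:ODE},
\[
|t\,(z-\bar z)_t|\le C_1|z-\bar z|+C_1t^{M+1-3\nu},
\]
where $C_1$ depends only on $\lambda_*$. Take $M\ge C_1+3\nu$. Since
$z(\tau)=\bar z(\tau)$, Gronwall's lemma yields
\begin{equation}\label{zz}
|z-\bar z|\lesssim t^M/\omega .
\end{equation}
In particular, $|z|\le\frac34z_0$ for $t_0$ small.

\emph{Closing the bound on $\|\eps\|_{H^1}$.} Let $v=F+\tV+\eps$. By Lemma~\ref{L:W} and
\eqref{BS},
\[
|(Q,v)|\lesssim\omega,\qquad\int f'(Q)v^2\lesssim\omega^2 .
\]
The mass of $u_\tau$ is $\|Q\|_{L^2}^2+2(Q,v)+\|v\|_{L^2}^2$. Comparing it with its value
at the time $\tau$, where $v=F+\tV$, we get
\begin{equation}\label{mass}
\|v\|_{L^2}\lesssim\|q_0\|_{L^2}+\omega^{\frac12}.
\end{equation}
This is small when $x_0$ is large. From $E(Q)=0$ and the equation of $Q$,
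\[
\lambda^2E(u_\tau)=-(Q,v)+\frac12\|\nabla v\|_{L^2}^2
-\int\big[\Phi(Q+v)-\Phi(Q)-f(Q)v\big].
\]
By the Gagliardo--Nirenberg inequality, the last integral is
$O(\omega^2+\|v\|_{L^2}^{4/3}\|\nabla v\|_{L^2}^2)$. Now $\omega/\lambda^2\approx t^{\nu-1}$
and $\|\nabla F\|_{L^2}=\lambda\|\nabla q\|_{L^2}$. At the time $\tau$, the identity
therefore gives $|E(u_\tau)|\lesssim\|q_0\|_{H^1}^2+\tau^{\nu-1}$. At the time $t$, it then
gives
\begin{equation}\label{grad}
\lambda^{-2}\|\nabla v\|_{L^2}^2\lesssim\|q_0\|_{H^1}^2+t^{\nu-1}.
\end{equation}
By \eqref{q0}, \eqref{mass} and \eqref{grad},
$\|\eps\|_{H^1}\lesssim x_0^{1/2-a}+t^{(\nu-1)/2}$. This is at most $\alpha^*/2$ for $x_0$
large and $t_0$ small.

\emph{Conclusion.} Under \eqref{BS}, $\|u_\tau(t)\|_{H^1}\lesssim\tau^{-\nu}$, so the
solution cannot blow up. By Lemma~\ref{L:mod} and continuity, \eqref{dec} and \eqref{BS}
hold on all of $[\tau,t_0]$. By \eqref{mass} and \eqref{grad}, the $H^1$ distance from
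$u_\tau(t)$ to the soliton with parameters $(\lambda,\sigma)$ is
$O(x_0^{1/2-a}+t^{(\nu-1)/2})$. By \eqref{zz}, the $H^1$ distance from this soliton to
$\bar Q(t)$ is bounded by a constant times
\[
\frac1\lambda\Big(\frac{|\lambda-\bar\lambda|}\lambda+\frac{|\sigma-\bar\sigma|}\lambda\Big)
\lesssim\frac{t^M}{\lambda\omega^2}\lesssim t .
\]
This proves \eqref{unif} for $x_0$ large and $t_0$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T}]
Choose $\lambda_*$ by Lemma~\ref{L:adm}, with $p=1$ if $\nu<\nu_*$, and apply
Proposition~\ref{P:unif}. As $\tau\to0$, the solutions $u_\tau$ are bounded in $H^1$ on
every compact subinterval of $(0,t_0]$. By Proposition~\ref{P:cauchy}(3) and a diagonal
argument, there are a sequence $\tau_j\to0$ and a solution $u^\flat\in C((0,t_0],H^1)$ of
\eqref{ZK} such that $u_{\tau_j}(t)\rightharpoonup u^\flat(t)$ in $H^1$ for each $t$. By
\eqref{unif},
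\[
\|u^\flat(t)-\bar Q(t)\|_{H^1}\le\delta\qquad\text{for }0<t\le t_0 .
\]
Let $\lambda_0=\bar\lambda(t_0)\le1$, $\sigma_0=\bar\sigma(t_0)$ and $T=t_0/\lambda_0^3$.
For $0\le t<T$, set
\[
u(t,x)=\lambda_0^{\frac32}\,u^\flat\big(\lambda_0^3(T-t),\,\sigma_0-\lambda_0x_1,\,
\lambda_0x'\big).
\]
This is a solution of \eqref{ZK}. Since $\lambda_0\le1$, the rescaling does not increase
$H^1$ norms. Therefore $\|u(0)-Q\|_{H^1}\le\delta$, and \eqref{form} holds with
\[
\lambda(t)=\frac{\bar\lambda(\lambda_0^3(T-t))}{\lambda_0},\qquad
\sigma(t)=\frac{\sigma_0-\bar\sigma(\lambda_0^3(T-t))}{\lambda_0}.
\]
By Lemma~\ref{L:ODE}, as $t\uparrow T$ we have $\sigma(t)\to+\infty$ and
\[
\lambda(t)\sim\ell\,(T-t)^\nu\,p\big(\log(\lambda_0^3(T-t))\big),\qquad
\ell=\lambda_0^{3\nu-1}.
\]
This gives \eqref{rate}, and $\lambda(t)\sim\ell(T-t)^\nu$ when $p=1$. Finally, by
\eqref{form}, $\|\nabla u(t)\|_{L^2}$ differs from $\|\nabla Q\|_{L^2}/\lambda(t)$ by at
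most $\delta$. Hence $u$ blows up at the time $T$, with the announced rate.
\end{proof}

\appendix
\section{The Cauchy problem}\label{A}
Local well-posedness for \eqref{ZK} is due to \cite{LR}. We give a short proof at the
level of $H^1$, because we also need weak limits of solutions and localized energy
identities. For an interval $J$ with $|J|\le\frac12$, let
\begin{align*}
\|v\|_{X_J}&=\|v\|_{L^\infty_JL^2_x}+\|v\|_{L^4(J\times\RR^3)}
+\|\nabla v\|_{L^\infty_{x_1}L^2_{x',J}},\\
\|u\|_{Y_J}&=\|u\|_{X_J}+\|\nabla u\|_{X_J}+|J|^{-\frac18}\|u\|_{L^2_{x_1}L^8_{x',J}}.
\end{align*}
In this article, a solution is a function in $C(H^1)$ that satisfies \eqref{ZK} and
belongs to $Y_J$ for every short compact subinterval $J$ of its interval of definition.

\begin{proposition}\label{P:cauchy}
\begin{enumerate}
\item For $u_0\in H^1$, there is a unique solution with $u(0)=u_0$ on an interval
$J=[-T_0,T_0]$, where $T_0$ depends only on an upper bound for $\|u_0\|_{H^1}$. It
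satisfies $\|u\|_{Y_J}\lesssim\|u_0\|_{H^1}$.
\item Solutions conserve the mass and the energy.
\item Consider a sequence of solutions that is bounded in $H^1$ on a compact interval.
Then a subsequence converges to a solution, weakly in $H^1$ at each time.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Linear estimates.} Let $\mathsf U(t)=e^{-t\partial_1\Delta}$. We claim that
\begin{equation}\label{lin}
\|\mathsf U(t)\varphi\|_{X_J}\lesssim\|\varphi\|_{L^2},\qquad
\|\mathsf U(t)\varphi\|_{Y_J}\lesssim\|\varphi\|_{H^1}.
\end{equation}
The smoothing estimate in $L^\infty_{x_1}L^2_{x',J}$ follows from Plancherel's theorem,
since $\partial_{\xi_1}(\xi_1|\xi|^2)\ge|\xi|^2$. For the $L^4$ estimate we argue as in
\cite{HK}. For fixed $\xi_1$, $\mathsf U(t)$ acts in $x'$ as the Schr\"odinger group at the
time $\xi_1t$, up to a phase. The Strichartz inequality in $\RR^2$ then bounds
$|\partial_1|^{1/4}\mathsf U(t)\varphi$ in $L^4_{t,x'}L^2_{x_1}$, and
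$\dot H^{1/4}(\RR)\subset L^4(\RR)$. Finally, Ribaud and Vento \cite{RV} proved that
\[
\|\mathsf U(t)\varphi\|_{L^2_{x_1}L^\infty_{x',J}}\le C_\gamma\|\varphi\|_{H^\gamma}
\qquad\text{for }\gamma>1 .
\]
We interpolate this estimate, for $\gamma=\frac98$ and on each dyadic block, with
$\|\mathsf U(t)\varphi\|_{L^2(J\times\RR^3)}=|J|^{1/2}\|\varphi\|_{L^2}$. This bounds the
$L^2_{x_1}L^8_{x',J}$ norm by $|J|^{1/8}\|\varphi\|_{H^1}$, and \eqref{lin} is proved.

By \eqref{lin}, $\mathsf U(t)$ maps $L^2$ into $L^3(J\times\RR^3)$. By duality,
$\|\int_J\mathsf U(-t)g\,dt\|_{L^2}\lesssim\|g\|_{L^{3/2}(J\times\RR^3)}$. In each of the
norms above, the square of the norm of a sum of functions with disjoint time supports is
at most the sum of the squares. Since $\frac32<2$, the argument of Christ and Kiselev
\cite{CK} applies. It shows that the Duhamel integral of $g$ is bounded in $X_J$ by
$\|g\|_{L^{3/2}}$, and in $Y_J$ by $\|g\|_{L^{3/2}}+\|\nabla g\|_{L^{3/2}}$. In the latter
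case it belongs to $C(J,H^1)$.

\emph{Nonlinear estimate.} Let $u_1,u_2\in Y_J$, and set $\mathsf u=|u_1|+|u_2|$ and
$\mathsf a=\int_0^1f'(\theta u_1+(1-\theta)u_2)\,d\theta$. Then
$|\mathsf a|\lesssim\mathsf u^{4/3}$ and
$|\nabla\mathsf a|\lesssim\mathsf u^{1/3}(|\nabla u_1|+|\nabla u_2|)$. By H\"older's
inequality on $J\times\RR^3$,
\begin{equation}\label{nl}
\|\partial_1(\mathsf av)\|_{L^{3/2}}\lesssim
\|\mathsf u\|_{L^2_{x_1}L^8_{x',J}}^{\frac43}\|\partial_1v\|_{L^\infty_{x_1}L^2_{x',J}}
+\|\mathsf u\|_{L^2}^{\frac13}\big(\|\nabla u_1\|_{L^4}+\|\nabla u_2\|_{L^4}\big)\|v\|_{L^4}.
\end{equation}
The right-hand side is
$O\big(|J|^{1/6}(\|u_1\|_{Y_J}+\|u_2\|_{Y_J})^{4/3}\|v\|_{X_J}\big)$. We apply this to
$f(u_1)-f(u_2)=\mathsf a(u_1-u_2)$ and to $\nabla f(u)=f'(u)\nabla u$. For $|J|$ small, the
Duhamel map preserves a ball of $Y_J$ and is a contraction on it for the norm of $X_J$.
The ball is complete for this norm, which gives the existence in (1). The coefficients in
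\eqref{nl} tend to $0$ when $J$ shrinks, which gives the uniqueness.

\emph{Weak limits.} By (1), the sequence in (3) is bounded in $Y_J$ on short intervals,
and its time derivatives are bounded in $H^{-2}$. A subsequence converges in
$C(L^2_{\rm loc})$ and weakly in $H^1$ at each time. The limit belongs to $Y_J$ and solves
\eqref{ZK} in the sense of distributions. By \eqref{nl} and the Duhamel formula, it is
continuous with values in $H^1$.

\emph{Identities.} Let $u^\theta=j_\theta*u$ be a mollification in space. It solves
\eqref{ZK} with the source $g^\theta=\partial_1[f(u^\theta)-j_\theta*f(u)]$. The estimates
leading to \eqref{nl} show that $g^\theta$ and $\nabla g^\theta$ tend to $0$ in
$L^{3/2}(J\times\RR^3)$. On the other hand, $u^\theta$, $\nabla u^\theta$ and
$f(u^\theta)$ are bounded in $L^3(J\times\RR^3)$. For the last of these, we use
$u\in L^\infty_JL^6\cap L^4_JL^\infty\subset L^{10}(J\times\RR^3)$. The contribution of the
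source to the variations of the mass and of the energy thus tends to $0$, which proves (2).
\end{proof}

The same argument justifies the identity for $\cH_s$ in the proof of
Proposition~\ref{P:en}. In the variable $x$, $\cH$ is an energy with a bounded weight,
evaluated on the difference between $u$ and a smooth function, so no decay of $u$ is
needed. After the integrations by parts, second derivatives of $\eps$ occur only against
$\psi'$ and $\psi''$, which decay exponentially in $y_1$. These terms pass to the limit
because $\nabla^2u\in L^\infty_{x_1}L^2_{x',J}$.

\end{document}
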